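# Two Counters Suffice with Polynomial Overhead

Claude

*Autonomous unpublished manuscript*

**Abstract.** Minsky showed that two counters can simulate any number of counters, at the price of an exponential increase in counter values and in running time. We show that a polynomial increase is enough. The simulation is deterministic and proceeds step by step. We derive two consequences: 1) reachability for two-counter automata with unary updates and doubly exponentially bounded counters is ExpSpace-complete, as conjectured by Czerwiński and Orlikowski, and 2) two counters bounded by $2^{O(s)}$ are exactly as powerful as a work tape of length $O(s)$. In particular, L and NL are the polynomial-time classes of two-counter automata.

## 1 Introduction

Counter automata are the usual source of hardness results for infinite-state systems. A reduction spends resources on every counter that it simulates, so the number of counters matters. This is especially visible for vector addition systems with states (VASSes) of fixed dimension, where the standard reductions pay one dimension per counter [CO22].

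Minsky [Min67] proved that two counters are enough for universal computation. He stores the values $n_1,\dots,n_k$ as a product of prime powers $p_1^{n_1}\cdots p_k^{n_k}$. Values bounded by $B$ thus become exponential in $B$, and so does the time of a single step.

With three counters there is no such loss. Fischer, Meyer and Rosenberg [FMR68] showed that three counters bounded by $2^{O(s)}$ simulate a work tape of length $s$ (see also [Pet15]). With two counters, the classical constructions need values doubly exponential in $s$. Deterministic two-counter automata also have provable limitations. Given $n$ in a counter, they can neither compute $2^n$ [Sch72] nor decide whether $n$ is a square [IT93].

Czerwiński and Orlikowski [CO22] met this gap in their lower bounds for VASSes. Using an encoding due to Lasota, with one prime per tape cell, they proved that reachability for exponentially bounded two-counter automata is PSpace-hard. That encoding needs a program as long as the tape. For ExpSpace-hardness they therefore used three counters, and they conjectured that two are enough. The additional exponential still appears in recent reductions, for example in [B+26, Lemma 13]. We know of no published general simulation by two counters that avoids it.

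**Our contribution.** We show that Minsky's theorem holds with polynomial overhead. A *routine* is a deterministic two-counter automaton with one entry state and finitely many exit states.

**Theorem 1.** For every $k$ there are a constant $c$ and routines $\mathrm{Init}$, $\mathrm{Inc}_i$, $\mathrm{Dec}_i$, $\mathrm{Zero}_i$ ($1\le i\le k$) with the following property. Take any sequence of increments, decrements and zero-tests on $k$ counters that start at zero and stay nonnegative. Run $\mathrm{Init}$ from $(0,0)$, and then the corresponding routines in order. Then:

1. every $\mathrm{Zero}_i$ reports correctly whether counter $i$ is zero;
2. as long as the $k$ counters have not exceeded $B$, every routine takes at most $(B+2)^c$ steps and keeps both its counters below $(B+2)^c$.

The routines do not depend on $B$, and the bounds do not depend on the number of operations performed. Polynomial overhead is the best possible: there are $(B+1)^k$ distinguishable counter contents, so $c\ge k/2$. The theorem is compatible with [Sch72, IT93], because those results concern inputs placed in a counter without encoding.

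The first consequence is the conjecture of [CO22].

**Corollary 2.** The reachability problem for $2^{2^n}$-bounded two-counter automata with unary updates is ExpSpace-complete.

The second is that the theorem of Fischer, Meyer and Rosenberg holds with two counters.

**Corollary 3.** For every function $s\ge1$, two-counter automata with counters bounded by $2^{O(s)}$ accept the same languages as Turing machines with work space $O(s)$. This holds for deterministic and for nondeterministic machines, with one-way or with two-way input. Two-way two-counter automata running in polynomial time accept exactly L if deterministic, and exactly NL if nondeterministic.

The proof keeps Minsky's product in floating-point form and introduces a way to read all its digits without destroying it. We use several known ideas. The view of two counters as one arithmetic register goes back to [Min67, Sch72]. Our reading procedure treats the register like the store of a stack automaton [GGH67], and its shift operation resembles numeration in a rational base [AFS08]. We also use logarithmic-space arithmetic [CDL01, HAB02], an argument of Nepomnjaščiĭ [Nep70], and Baker's theory of linear forms in logarithms [Bak75].

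**Organisation of the paper.** Section 2 fixes the models and recalls the known tools, and Section 3 sketches the construction. Section 4 shows how to read the digits of the register, and Section 5 how to remove digits safely. Theorem 1 is proved in Section 6 and the corollaries in Section 7. Section 8 lists open problems.

## 2 Preliminaries

**Basic notions.** We write $|x|$ for the number of binary digits of $x\in\mathbb N$, and $v_p(x)$ for the exponent of a prime $p$ in $x$. Digits are numbered from the lowest one, which has position $0$. To *append* a word of digits to a number means to write it at the low end.

**Counter automata.** A counter automaton has a finite control and counters over $\mathbb N$. A transition changes a counter by one or tests it for zero. When the automaton accepts a language, it also has a read-only input tape.

For the reachability problem we follow [CO22]. An accepting run leads from the initial to the accepting state, with all counters zero at both ends. An automaton is $B$-bounded if the sum of its counters stays below $B$ on all accepting runs. The problem for $f$-bounded automata asks, given $n$ in unary and an $f(n)$-bounded automaton, whether there is an accepting run.

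**Register programs.** A *register program* has a deterministic finite control and one register $x\in\mathbb N$. For constants $a\ge1$ and $b\in\mathbb Z$, it may perform $x:=ax+b$, perform $x:=\lfloor x/a\rfloor$, or branch on $x\bmod a$. A routine executes such an instruction by moving $x$ to the second counter and back.

A run is *within length $\lambda$* if the register never has more than $\lambda$ binary digits. A terminating run repeats no configuration. So if it is within length $\lambda$, the routine takes $2^{O(\lambda)}$ steps and its counters stay below $2^{O(\lambda)}$. From now on we only write register programs.

A *test* is a register program that, on the inputs under consideration, terminates with the original value in the register. It reports one of finitely many answers through its exit state.

**Prime-power technique.** Suppose that $y$ is not divisible by the distinct primes $\pi_1,\dots,\pi_j$. The exponents in $y\pi_1^{n_1}\cdots\pi_j^{n_j}$ can then serve as counters, within length $O(|y|+n_1+\dots+n_j)$. We combine this with the following form of the simulation in [FMR68].

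**Fact 4.** For every Turing machine and every $\varepsilon>0$, some counter automaton simulates it step by step with counter values $O(2^{\varepsilon s})$, where $s$ is the work space used so far.

Indeed, distribute the cells cyclically over sufficiently many tracks, cut each track at the head into two stacks, and store each stack as a number.

**Rudimentary properties.** A property of a word $w$ is *rudimentary* if it has the form
$$\mathsf Q_1w_1\cdots \mathsf Q_uw_u\;R(w,w_1,\dots,w_u).$$
Here each $\mathsf Q_i$ is $\exists$ or $\forall$, the $w_i$ range over words of length linear in that of $w$, and $R$ is decidable in logarithmic space. Numbers and tuples are coded as words. A function with output of linear length is rudimentary if its graph is.

The class is closed under Boolean operations and under these quantifiers. Hence it is also closed under substituting rudimentary functions and under selecting least witnesses.

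**Fact 5** ([CDL01, HAB02])**.** Sums and products of lists of binary integers, and integer quotients, are computable in logarithmic space.

We use two consequences.

- **(A1)** The natural logarithm of an $n$-digit number can be approximated to $O(n)$ digits in space $O(\log n)$. To do so, remove a power of two and sum $O(n)$ terms of the series for $\ln(1-z)$ with $0\le z\le1/2$.
- **(A2)** Apply to an $n$-digit number $O(n)$ steps $z\mapsto(\alpha z+\alpha')/\alpha''$ with bounded integer coefficients. The coefficients of each step are determined by a given instruction and by $z$ modulo a constant. Every intermediate value is a rudimentary function of the input and the instructions. Indeed, once all the residues are guessed, each value is a sum of products, and each guess can be checked.

**Linear forms in logarithms.** We need the following case of the theorem of Baker and Fel'dman.

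**Fact 6** ([Bak75, Theorem 3.1])**.** For every finite set $P$ of primes there is a constant $C$ such that
$$\Big|\sum_{p\in P}e_p\ln p\Big|\ge H^{-C}$$
for all $H\ge2$ and all nonzero $e\in\mathbb Z^P$ with $\max_p|e_p|\le H$.

## 3 Overview

**Floating-point encoding.** Minsky's number $p_1^{n_1}\cdots p_k^{n_k}$ may have about $B$ digits. By Fact 6, its $O(\log B)$ leading digits already determine the exponents. We therefore keep only $L=O(\log B)$ digits. An update multiplies the register by $p_i$ or $1/p_i$, rescales it and rounds it. A zero-test has to recover the exponents from the digits.

**Reading the digits.** A register program sees only residues modulo constants. It can create auxiliary counters by the prime-power technique, but an addition makes them inaccessible, and additions are needed to move through the digits. In Section 4 we first read a window of $O(\log L)$ digits, using discrete logarithms. We then use this window as a memory that survives additions. As a result, every rudimentary property of the lowest $O(L)$ digits can be tested within length $O(L)$.

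**Finding the end of the number.** The program does not know $L$. It reads from the low end and takes the first long block of zeros for the leading zeros. So we must avoid numbers with a long inner block of zeros, and removing low digits may bring such a block too close. In Section 5 we introduce a *jump*, which passes the block but lengthens the register in proportion to the distance covered. For all but an exponentially small fraction of numbers, jumps are rare enough for the register to shrink.

**Avoiding the exceptions.** In Section 6 we multiply the encoding by a *seed*, chosen so that no encoding is exceptional. A counting argument shows that such a seed exists, and the program finds it by tests. We also keep the rounding errors from accumulating, and we increase $L$ when the counters grow.

## 4 Reading the digits of the register

We begin with a test that reads few digits at exponential cost. The cost depends on the largest prime factor of the base, not on the base itself.

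**Lemma 7.** Let $Q$ be a product of distinct odd primes, the largest being $q$, and let $c$ be a constant. Let $\mathcal M$ be a deterministic Turing machine with finitely many possible outputs, which may ask for residues $x\bmod Q^j$. There is a test with the following property. If on $x$ the machine halts, asks only for $j\le\mu$, and uses at most $c\mu$ cells, then the test returns its output within length $O(|x|+q^\mu)$.

*Proof.* By the Chinese remainder theorem and Dirichlet's theorem, some prime $\gamma$ is a primitive root modulo $p^2$ for every prime $p\mid Q$. It then generates the units modulo every power of such a $p$. Let $\Pi$ be the product of $\gamma$ and sufficiently many further primes not dividing $Q$.

Replace $x$ by $y=\Pi x+1$. By Fact 4 we can simulate $\mathcal M$ in the exponents of the further primes, with values $O(2^\mu)$. At the end we clear these exponents and restore $x$. Since $\Pi$ is invertible modulo $Q$, it remains to find $y\bmod p^j$ for $p\mid Q$ and $j\le\mu$.

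*A probe.* Suppose that a unit $u$ modulo $p^j$, with $j\le\mu+1$, is written on the simulated tape. We show how to learn the parity of $v_p(y\tilde u-1)$ for some integer $\tilde u\equiv u\pmod{p^j}$.

The register holds $yw$, where $w$ is the product of the prime powers in use. A second group of prime-power counters copies their exponents and searches for $e\in[1,p^j]$ with $w\gamma^e\equiv u\pmod{p^j}$. The search takes space $O(\mu)$, so Fact 4 applies again. The second group then multiplies the register by $\gamma^e$ and clears itself. The register now holds $y\tilde u$ with $\tilde u=w\gamma^e$.

Subtract $1$. The result is positive and not divisible by $\gamma$. Replace its factors $p$ by factors $\gamma$, one at a time, counting them modulo two. Then change all factors $\gamma$ back to $p$, add $1$, and divide by $\gamma$ as long as possible. This restores $yw$. The replacement multiplies the length by at most a constant, so the probe is within length $O(|x|+q^\mu)$.

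*Finding the residues.* We know $y^{-1}\bmod p$ by branching directly. Suppose that we know $y^{-1}\bmod p^j$, where $1\le j<\mu$. Probe each of its $p^2$ lifts $u$ modulo $p^{j+2}$. All the resulting valuations are at least $j$, and some lift has valuation exactly $j+1$. Any lift whose valuation differs from $j$ in parity satisfies $yu\equiv1\pmod{p^{j+1}}$. So we learn $y^{-1}\bmod p^{j+1}$. ∎

Now fix a base $b\ge2$. Let $x|_m$ be the word of the $m$ lowest base-$b$ digits of $x$, including leading zeros if necessary.

A *question* is a pair $(\Phi_{\rm yes},\Phi_{\rm no})$ of properties of words. It has the *answer yes* on $x$, with *radius* $r\ge1$, if $x|_m$ satisfies $\Phi_{\rm yes}$ for all $m\ge r$ and satisfies $\Phi_{\rm no}$ for no $m$. The answer no is defined symmetrically.

We first treat *first-order* questions, whose two properties are given by first-order sentences. The variables range over positions. An atomic formula either states the digit at a position, or is a *numerical predicate*: a relation between positions that is decidable in linear space from their binary expansions.

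**Lemma 8.** For every first-order question there is a test that returns the answer on $x$ within length $O(|x|+r)$, whenever there is an answer with radius $r$.

*Proof.* Let $v$ bound the quantifier depth of the two sentences, and put $c=2(v+7)$. For a large prime $q$, let $M=q^c$, and let $Q$ be the product of the odd primes up to $q$ that do not divide $b$. This product grows faster than any power of $q$. So we can fix $q$ with
$$Q\ge M^2+b+3\qquad\text{and}\qquad M\ge64bc .$$

*The stack.* We apply two kinds of operations to the register $z$, which initially equals $x$:

- a *push* of a letter $\sigma\in[b,Q-1]$ sets $z:=Qz+\sigma$;
- a *shift* sets $z:=Q\lfloor z/b\rfloor+\sigma$, and its letter is $\sigma=z\bmod b$.

In both cases the new residue $z\bmod Q$ is the letter of the operation. The operation is undone by $z:=\lfloor z/Q\rfloor$ or by $z:=b\lfloor z/Q\rfloor+\sigma$, respectively. Thus the letters form a stack. By undoing operations on residues, its top $\mu$ letters can be computed from $z\bmod Q^\mu$ in space $O(\mu)$. With $j$ letters on the stack, the register has length $O(|x|+j)$.

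Among the letters that can be pushed, choose three markers $\vdash,\#,\$$ and $M^2$ data letters. For $\nu=1,2,\dots$ we evaluate both sentences on $x|_m$ with $m=M^\nu$, until one of them holds. This happens for some $m\le Mr$. We then empty the stack, which restores $x$.

A *field* consists of $\nu$ data letters and holds a number below $m^2$. The stack will be a sequence of *blocks*, each of at most $(v+7)\nu$ letters. The bottom block starts with $\vdash\$^\nu$, and the others start with $\#\$^\nu$. The *window* consists of the two top blocks, or of the whole stack if it has just one block.

The window has at most $c\nu$ letters, and $q^{c\nu}=m$. By Lemma 7, the program can therefore consult any fixed finite-valued function of the window that is computable in space $O(\nu)$, within length $O(|z|+m)$. In particular, it can write a new block letter by letter, if the block is such a function of the previous one.

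*Quantifiers.* The bottom block has one field for each variable in scope, and the finite control stores the truth values found so far. To increment the top field, the program pops its trailing maximal letters, increases the next letter, and refills the field. The window tells it when a field is full and when its value is $m-1$. Numerical predicates are also functions of the window. It remains to read a digit of $x$.

*Digits from approximations.* Let $x_i$ be the digit at position $i$, and let $\varphi_i=(x\bmod b^i)/b^i$. Then
$$\varphi_{i+1}=(x_i+\varphi_i)/b .$$
The three digits below position $i$ determine $\varphi_i$ to within $1/8$. Together with an approximation of $\varphi_{i+1}$ modulo $1$ to within $1/(8b)$, they determine $x_i$. So one more field in the bottom block lets us scan the digits from position $0$ to the desired one, keeping the last three in the finite control. It remains to approximate $\varphi_i$ for a number $i\le m$ stored in that field.

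*Computing the approximation.* Let $\sigma_1,\sigma_2,\dots$ be the letters of the stack from the bottom. Let $z_j$ be the register after the first $j$ operations, and $s_j$ the number of shifts among them. Put
$$t_j=\begin{cases}-\sigma_j\,b^{s_{j-1}}Q^{-j}&\text{for a push,}\\ (Q-b)\,\sigma_j\,b^{s_{j-1}}Q^{-j}&\text{for a shift.}\end{cases}$$
Induction on $j$ gives
$$x=t_1+\dots+t_j+b^{s_j}Q^{-j}z_j .$$
We read this identity modulo $b^i$, where $Q$ is invertible. If $s_j=i$, the last term vanishes, and so
$$\varphi_i\equiv\sum_{n\le j}\frac{t_n\bmod b^i}{b^i}\pmod 1.\tag{1}$$

The program now adds blocks to the stack. Each consists of $\#\$^\nu$, a record of four fields $(i,j,s_j,\alpha_j)$, and $\min(\nu,i-s_j)$ shifts. Here $j$ is the number of letters below the block, and
$$\alpha_j=\Big(\sum_{n\le j}\Big\lfloor m^2\cdot\frac{t_n\bmod b^i}{b^i}\Big\rfloor\Big)\bmod m^2 .$$
The last block is the first one with $s_j=i$. There are at most $m/\nu+3$ blocks, and hence at most $4cm<m^2$ letters. So all the numbers fit into their fields.

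By Fact 5, each summand of $\alpha_j$ is computable in space $O(\log m)$ from $\sigma_n$, $s_{n-1}$, $n$ and $i$. For this we use that the inverse of $Q$ modulo $b^i$ is $(1+ub^i)/Q$ for a suitable $u<Q$. Each record is therefore computable from the preceding block in space $O(\nu)$, as required.

By (1), the final value $\alpha_j/m^2$ approximates $\varphi_i$ modulo $1$ to within $4c/m\le1/(16b)$. The program rounds it to a multiple of $1/(16b)$, stores it in the finite control, and pops back to the bottom block. The stack always has $O(m)=O(r)$ letters, which gives the length bound. ∎

**Theorem 9.** Lemma 8 also holds for questions given by two rudimentary properties.

*Proof.* On words of length $m\ge2$, a rudimentary property can be written as
$$\mathsf Q_1X_1\cdots\mathsf Q_uX_u\;\chi,$$
where the $X_i$ are sets of positions and $\chi$ is first-order. This is known [Nep70, MO97], and we recall the argument.

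A word of length $O(m)$ is coded by a fixed number of sets. A configuration of a logarithmic-space machine is coded by a fixed number of positions, and the one-step relation is first-order. A list of $\lceil\sqrt m\rceil+1$ configurations has $O(m)$ bits, so it fits into a fixed number of sets, from which its entries are first-order definable. Quantifying such a list expresses reachability within $\lceil\sqrt m\rceil^{j+1}$ steps in terms of reachability within $\lceil\sqrt m\rceil^{j}$ steps. A fixed number of rounds covers the whole computation. Finally, the set quantifiers are moved to the front by replacing the position quantifiers above them with quantifiers over singletons.

We try $m=2,3,\dots$ until one of the two properties holds for $x|_m$. We use the three-digit words $100$ and $101$ as bits, and $110$ as a delimiter. Append to $x$ a delimiter and $m$ zero bits, which serve as a ruler. For each $X_i$ in turn, append a delimiter and $m$ bits. The values of the last set are enumerated by removing and appending digits, as for the fields in Lemma 8.

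This procedure needs to know whether the last bit string is as long as the ruler, and whether $\chi$ holds. Both are first-order questions about the current register, with radius $O(m)$. Indeed, the finite control knows the number of delimiters. The sentences locate them, starting from the low end, and require $m$ further digits to be visible. They then address the sets and $x|_m$ by arithmetic on positions. Lemma 8 provides the tests. ∎

## 5 Shrinking the register

From now on digits are binary unless stated otherwise. Fix an absolute constant $g\ge40000$, large enough for the estimate (5) below.

**Clean numbers.** A *gap* of $x\ge1$ is a number $l<|x|$ such that the digits of $x$ at positions $l,\dots,2l+g-1$ are all zero. We call $x$ *clean* if it has no gap. A word is *admissible* if its highest digit is $1$ and it has no $g$ consecutive zeros. If $g$ divides $n$, there are at least $2^{n-n/g}$ admissible words of length $n$.

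**Lemma 10.**

1. Every rudimentary property can be tested on clean numbers $x$ within length $O(|x|)$.
2. Appending an admissible word to a clean number gives a clean number.

*Proof.* For clean $x$, the least $l$ with zeros at positions $l,\dots,2l+g-1$ is $|x|$. So $x|_m$ reveals all of $x$ as soon as it contains such a block. This gives a rudimentary question with radius $2|x|+g$, and Theorem 9 applies.

Suppose that appending an admissible word of length $n$ to $x$ produces a gap $l$. The block of zeros neither lies inside the word nor contains its highest digit, so $l\ge n$. Then $l-n$ is a gap of $x$. ∎

**Moves.** Fix a *divisor* $d\in\{2,10\}$ and a *bias* $\beta\in\{-1000,1000\}$. Section 6 uses these two choices to keep the encoding from drifting. Let
$$T(z)=5\lfloor z/2\rfloor+2+(z\bmod2).$$
The *move of weight $h$* is the map
$$J_1(x)=\Big\lfloor\frac{x+\beta}{d}\Big\rfloor,\qquad J_h(x)=T^{h+1}\big(5^h(10(x+\beta)+1)\big)\quad(h\ge2).$$
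We call $J_1$ a *division* and the other moves *jumps*. The formulas make sense for all integers. Since $0<T(z)-5z/2\le2$, we have
$$J_h(x)=\lambda_h(x+\beta+\varepsilon)\ \text{ with }|\varepsilon|<10,\qquad\lambda_1=\frac1d,\qquad\lambda_h=\frac{5^{2h+2}}{2^h}\quad(h\ge2).\tag{2}$$
In particular, a jump satisfies $x<J_h(x)\le2^{6h}x$ for all sufficiently large $x$. Since $T(z+2u)=T(z)+5u$, we also have
$$J_1(x+du)=J_1(x)+u,\qquad J_h(x+2^hu)=J_h(x)+5^{2h+2}u\quad(h\ge2).\tag{3}$$

**Lemma 11.** Let $\rho\in\{1,p,1/p\}$ for an odd prime $p$, and let $h(x)\in[1,|x|]$ be a rudimentary function. Some register program maps every sufficiently large clean $x$ to $J_{h(x)}(\lfloor\rho x\rfloor)$ within length $O(|x|)$.

*Proof.* Write $h=h(x)$ and $y=\lfloor\rho x\rfloor$, and store $x\bmod p$ in the finite control. Lemma 10 tells us whether $h=1$, and that case is immediate. Otherwise, set the register to $w=10(y+\beta)+1$ and proceed in three stages.

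First, double the register until it equals $2^hw$. As $w$ is odd, the $m>j$ lowest digits of $2^jw$ determine $j$ and $x\bmod 2^{m-j-1}$. As $x$ is clean, they reveal $x$ once $m\ge j+1+2|x|+g$. So Theorem 9 lets us test whether $j=h$.

Second, replace all factors $2$ by factors $5$, obtaining $5^hw$.

Third, apply $T$ exactly $h+1$ times. To know when to stop, we read the register $z=T^s(5^hw)$ in base $5$. Its last digit is $2$ or $3$ if $s\ge1$, and $0$ if $s=0$. One application of $T$ is undone by
$$z\mapsto2\lfloor z/5\rfloor+(z\bmod5)-2,$$
which turns a residue modulo $5^m$ into one modulo $5^{m-1}$. We undo applications until the last digit is $0$, which gives $s$. Since $w\equiv1\pmod5$, counting the trailing zeros then gives $h$, once a nonzero digit is visible above them. By (A2), whether $s=h+1$ is a rudimentary question with radius $2h+2$. Theorem 9 applies with $b=5$. ∎

**Descents.** Fix distinct primes $p_1,\dots,p_k$ other than $2$ and $5$, and an integer $\kappa$ such that all $p_i\le2^\kappa$. A *mode* is a triple $(\rho,d,\beta)$ with $\rho\in\{p_i,1/p_i:1\le i\le k\}$. There are $8k$ modes.

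Let $L$ be a large multiple of $200g$. Put
$$a=L/100,\qquad S=\begin{cases}2a&\text{if }d=2,\\ a/2&\text{if }d=10.\end{cases}$$
A *descent* from $y\ge2^L$ is a sequence of moves, starting at $y$, in which every result is clean and exactly the last result is below $2^L$. Its weight is the sum of the weights of its moves.

A number $x$ with $|x|=L$ is *stuck* if, for some mode, there is no admissible word $w$ of length $a$ such that $\lfloor\rho(2^ax+w)\rfloor$ has a descent of weight at most $S$. A sequence of moves of weight at most $S$ is coded by $O(L)$ bits. By (A2), it is therefore a rudimentary property that such a sequence is a descent. Hence being stuck is rudimentary too.

**Lemma 12.** For large $L$, at most $2^{L-L/20000}$ numbers are stuck.

*Proof.* Fix a mode. We count the numbers $y\in[2^L,2^{L+a+\kappa})$ on which the following search for a descent fails.

The search keeps a current value $x$, initially $y$, and a trial weight $h$, initially $1$. Its *position* $t$ is $h$ plus the total weight of the moves accepted so far. If $t>S$, the search fails. Otherwise it tries $J_h(x)$.

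- If $J_h(x)$ is clean, it accepts the move and sets $x:=J_h(x)$ and $h:=1$. It succeeds if now $x<2^L$.
- If not, it takes the least gap $l$ of $J_h(x)$ and sets $h:=h+2l+g$. We say that it *skips* the interval $[t,t+2l+g)$.

An acceptance increases the position by one, and a skip increases it by the length of the interval. The skipped intervals are disjoint. All values tried are below $2^{L+a+\kappa+6S}\le2^{L+14a}$.

*A failed search skips a lot.* Let $G$ be the total length of the skipped intervals. At least $S-G$ moves were accepted. At most $G$ of them are jumps, and these have total weight at most $2G$. The current value is still at least $2^L$, so by (2)
$$L\le L+a+\kappa+1+12G-(S-2G)\log_2d .$$
We have $S\log_2d\ge3a/2$ and $\log_2d<3.5$. Hence $19G\ge a/2-\kappa-1$, and for large $L$
$$G\ge a/40.\tag{4}$$

*There are few patterns of skips.* At most $S/g+1$ intervals are skipped. They are determined by the set of their left ends, the set of the right ends of all but the last, and the last gap. Both sets lie in $[1,S]$. The zeros of a gap lie below the highest digit, so every gap that occurs is at most $L/2+7a$. The number of patterns is therefore at most
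$$L\Big(\sum_{i\le S/g+1}\binom Si\Big)^2\le2^{a/400},\tag{5}$$
provided that $g$ is a sufficiently large absolute constant and $L$ is large.

*Each pattern fixes many digits.* Write $y=y_0+5^Sv$ with $0\le y_0<5^S$ and $0\le v<2^V$, where $V$ is least such that $5^S2^V\ge2^{L+a+\kappa}$. Then $V\ge L-4a$. Fix $y_0$ and a pattern.

The pattern determines the sequence of moves tried at each position. Let $F$ be their composition at position $t\le S$. By (3), there is an odd number $f$ such that
$$F(y+5^S2^tu)=F(y)+fu\qquad\text{for all }u\in\mathbb Z .$$
So, modulo two, digit $i$ of $F(y)$ equals digit $t+i$ of $v$ plus a function of the lower digits of $v$. A gap $l$ found at position $t$ therefore determines each digit of $v$ in $[t+l,\,t+2l+g)$ from the lower digits. These positions make up at least half of the skipped interval.

For the last interval we use only the first $a$ such positions, if there are more. All positions used are then below $S+(L/2+7a)+a<V$. By (4) there are at least $a/80$ of them. So at most a fraction $2^{-a/80}$ of the values $v$ fail with this pattern.

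*The count.* By (5), the search fails on at most $2^{L+a+\kappa+1-a/100}$ numbers $y$. A number $x$ that is stuck in this mode gives at least $2^{a-a/g}$ numbers $z=2^ax+w$, and the search fails on $\lfloor\rho z\rfloor$ for each of them. Every $y$ arises from at most $2^\kappa$ numbers $z$. Summing over the modes, the number of stuck $x$ is at most
$$8k\cdot2^{L+2\kappa+1-a/100+a/g}\le2^{L-a/200}$$
for large $L$. ∎

## 6 Simulating $k$ counters

Let $P=\{2,5,p_1,\dots,p_k\}$. We choose a large integer $D$, depending on $k$, and then a large multiple $L_0$ of $200g$. The numbers $L_j=D^jL_0$ are the *scales*. The simulation is divided into *epochs* $j=1,2,\dots$. In epoch $j$ we write
$$L=L_j,\qquad\ell=L_{j-1},\qquad\eta=2^{\ell-L}.$$

**Seeds.** A *seed* is an admissible word $\tau$ of length $L-\ell$. A *pair* $(A,e)$ consists of a number $A$ with $|A|=\ell$ and a vector $e\in\mathbb Z^P$ with all $|e_p|\le4^\ell$. For $x$ with $|x|=L$, put
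$$\theta_A=2^{L-\ell}A+\tau,\qquad E=\ln x-\ln\theta_A-\sum_{p\in P}e_p\ln p .$$
Let $\tilde E$ be the same expression with each logarithm replaced by an approximation to within $2^{-2L}$, computed by a fixed algorithm from (A1). Then $|\tilde E-E|\le\eta$.

We say that $x$ *represents* $(A,e)$ if $|\tilde E|\le3\eta$. This is decidable in logarithmic space. It holds whenever $|E|\le2\eta$, and it implies $|E|\le4\eta$.

A seed is *good* if every $x$ with $|x|=L$ represents at most one pair, and no stuck $x$ represents a pair.

**Lemma 13.** For suitable $D$ and $L_0$, every epoch has a good seed.

*Proof.* There are at least $2^{L-\ell-L/40000}$ seeds and $2^{O(\ell)}$ pairs. Throughout this proof, the hidden constants depend only on $k$.

Suppose that a stuck $x$ represents $(A,e)$. Given $x$, $A$ and $e$, this confines $\ln\theta_A$ to an interval of length $8\eta$. Since $\theta_A<2^L$, it confines $\tau$ to an interval of length $2^{\ell+3}$. By Lemma 12, at most $2^{L-L/20000+O(\ell)}$ seeds are excluded in this way.

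Suppose that some $x$ represents two different pairs $(A,e)$ and $(A',e')$. Then
$$\Big|\ln\frac{\theta_A}{\theta_{A'}}+\sum_{p\in P}(e_p-e'_p)\ln p\Big|\le8\eta .$$
If $A=A'$, Fact 6 bounds the left-hand side from below by $2^{-C(2\ell+1)}$. This is a contradiction when $D$ is large. If $A\ne A'$, then $\ln(\theta_A/\theta_{A'})$ is a monotone function of $\tau$, and its derivative has absolute value
$$\frac{|\theta_A-\theta_{A'}|}{\theta_A\theta_{A'}}\ge2^{-L-\ell}.$$
So the two pairs confine $\tau$ to an interval of length $2^{2\ell+4}$. This excludes $2^{O(\ell)}$ further seeds.

Since $\ell=L/D$, some seed remains when $D$ is large. ∎

In epoch $j$ we use the least good seed $\tau_j$. Goodness is rudimentary, so $\tau_j$ can be defined with quantifiers over words of length $O(L_j)$.

**Proof of Theorem 1.** Between operations we maintain the following invariant. Here $A$ is the value of the register at the end of the previous epoch, with $A=2^{L_0}-1$ in the first epoch.

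> The register $x$ is clean and $|x|=L$. There is a vector $e\in\mathbb Z^P$ with $|E|\le2\eta$ and $|e_5|\le L$. For each $i$, the entry $e_{p_i}$ is the change of counter $i$ since the start of the epoch, and $|e_{p_i}|<2^\ell$.

Both $x$ and $\theta_A$ have $L$ digits, so these bounds give $|e_2|=O(2^\ell+L)$, which is at most $4^\ell$. Thus $x$ represents $(A,e)$. It represents no other pair, and it is not stuck. These conclusions also hold when some $|e_{p_i}|$ equals $2^\ell$.

*Initialisation.* The routine $\mathrm{Init}$ sets the register to the constant $\theta_A$ of the first epoch. By Lemma 10, the invariant holds with $e=0$.

*Zero-tests.* The length of $x$ determines the epoch, and so $x$ determines $(A,e)$. In turn, $A$ determines the pair of the previous epoch, and so on down to the first epoch. Counter $i$ is the sum of the entries $e_{p_i}$ of these pairs. The scales grow geometrically, so the list of pairs has $O(L)$ bits. We can quantify it and check every entry. Hence "counter $i$ is zero" is a rudimentary property of $x$, and Lemma 10 gives $\mathrm{Zero}_i$.

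*Updates.* Let $\rho=p_i$ for $\mathrm{Inc}_i$ and $\rho=1/p_i$ for $\mathrm{Dec}_i$. The routine performs five steps.

1. Choose $d=10$ if $e_5>0$, and $d=2$ otherwise. Choose $\beta=-1000$ if $\tilde E>0$, and $\beta=1000$ otherwise.
2. Append the least admissible word $w$ of length $a$ for which $y=\lfloor\rho(2^ax+w)\rfloor$ has a descent of weight at most $S$.
3. Replace the register by $y$ and follow a descent of minimum weight.
4. Append ones until the register has $L$ digits.
5. If now $|e_{p_i}|=2^\ell$, append $\tau_{j+1}$ and begin epoch $j+1$.

We first check that a register program can do this. The word $w$ exists because $x$ is not stuck. The mode is kept in the finite control. In each step, the length of the register determines $L$. The conditions in steps 1 and 5 are rudimentary properties of a clean register.

Steps 2, 4 and 5 append one digit at a time. By Lemma 10 the register stays clean. The next digit, and whether to stop, are rudimentary functions of the register. In steps 2 and 5 this uses that its $L$ highest digits do not change.

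In step 3, always take the least $h$ that begins a descent of minimum weight from the current value. The remainder of such a descent again has minimum weight, so the total weight $W$ is at most $S$. The choice of $h$ is a rudimentary function of the clean register. Lemma 11 executes the first move with the given $\rho$, and the later moves with $\rho=1$. Lemma 10 tests whether the descent has ended.

All five steps are within length $O(L)$.

*The invariant is preserved.* We update $e$ according to the exact factors involved: $2^a$, $\rho$, the $\lambda_h$ of the moves, and the power of two in step 4. The entries $e_{p_i}$ are then correct. It remains to bound $E$ and $e_5$.

The last move of the descent is a division. Its input is below $2^{L+4}$, and its result is at least $2^{L-4}$. Step 2, the rounding in the definition of $y$, and step 4 change $E$ by at most $2\cdot2^{-L}$, $2^{-L}$ and $16\cdot2^{-L}$, respectively.

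By (2), a move from a value $z\ge2^L$ changes $E$ by an amount that has the sign of $\beta$ and absolute value between $495/z$ and $2020/z$. The last move alone contributes more than $30\cdot2^{-L}$. So the total change of $E$ has the sign of $\beta$, and its absolute value is at most
$$(2020\cdot2a+19)\,2^{-L}\le\eta .$$
If $|E|>\eta$ before the update, then $\tilde E$ has the sign of $E$, and the change is directed towards zero. Otherwise $|E|\le\eta$ before the update. In both cases $|E|\le2\eta$ afterwards.

Let $\Delta$ be the change of $e_5$. By (2), the factors of the moves multiply to $2^{-W}5^\Delta$, and $|\Delta|\le3W\le L$. If $d=2$, then $\Delta\ge0$. If $d=10$, then $W\le a/2$. The descent ends below $2^L\le2x$, and the errors amount to a factor less than two, so
$$\rho\,2^{a-W}5^\Delta\le4 .$$
For large $L$ this forces $\Delta<0$. The choice of $d$ in step 1 therefore preserves $|e_5|\le L$.

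If step 5 begins a new epoch, the register becomes the clean number $\theta_A$ of that epoch, and the invariant holds with $e=0$.

*The bounds.* Epoch $j\ge2$ begins only after some counter has changed by $2^{L_{j-2}}$. If the counters have not exceeded $B$, it follows that
$$L\le\max(L_1,\;D^2\log_2(B+1)).$$
Every routine terminates within length $O(L)$. Its running time and its counter values are therefore $2^{O(L)}\le(B+2)^c$, for a constant $c$ that depends only on $k$. ∎

## 7 ExpSpace-hardness and space-bounded computation

**Proof of Corollary 2.** For membership, guess the run step by step with the counters written in binary, and apply Savitch's theorem.

For hardness, fix a deterministic Turing machine that decides an ExpSpace-complete language in space $2^n$. By Fact 4, a fixed automaton with some number $k$ of counters simulates it with values $O(2^{2^n})$. Given an input of length $n$, add $O(n)$ states that write the input on the simulated tape. Replace every counter operation by its routine from Theorem 1. Begin with $\mathrm{Init}$, and empty both counters upon acceptance.

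The resulting two-counter automaton has unary updates and $O(n)$ states. It has an accepting run exactly when the input is accepted. The sum of its counters is always at most $2\big(O(2^{2^n})\big)^c$, which is below $2^{2^{n+c'}}$ for a constant $c'$. So it satisfies the boundedness promise with parameter $n+c'$. ∎

**Proof of Corollary 3.** Counters bounded by $2^{O(s)}$ can be stored in space $O(s)$. Conversely, Fact 4 replaces a work tape of length $O(s)$ by a fixed number of counters bounded by $2^{O(s)}$. Theorem 1 replaces these by two counters bounded by $2^{O(s)}$. Neither step affects the movement of the input head or introduces nondeterminism.

A logarithmic-space machine may be assumed to run in polynomial time, and each of its steps is simulated in polynomial time. In the other direction, an automaton running in polynomial time has polynomially bounded counters. This gives the statements about L and NL. ∎

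## 8 Future research

**The degree of the polynomial.** Our exponent is very large. It depends on the constant in Fact 6 and on the base used in Lemma 8. Counting configurations gives only the lower bound $k/2$. The best exponent is open already for $k=3$.

**Current counter values.** The cost of an operation in Theorem 1 depends on the largest value reached so far, because the scale never decreases. We do not know whether it can be made polynomial in the current values.

**VASSes in dimension four.** Reachability for binary 3-VASSes is PSpace-complete [C+26, WT26], and for binary 4-VASSes it is in ExpSpace [4V26]. The quadratic pairs technique of [CO22] simulates a bounded two-counter automaton in dimension four, starting from a configuration $(B,B^2,0,0)$. With Corollary 2, this gives ExpSpace-hardness when a doubly exponential $B$ is supplied succinctly. It does not settle the ordinary reachability problem for 4-VASSes, where such a pair would have to be produced by the system itself.
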